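\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{problem}{Problem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}

\title{Weak containment rigidity beyond distal actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove weak containment rigidity results for mixing and weakly mixing actions.

For every countable non-amenable group we construct free, mixing, strongly ergodic actions, indexed by the non-empty sets of natural numbers, among which weak containment, factoring and inclusion of the index sets coincide. Hence a countable group has continuum many pairwise weakly incomparable free ergodic actions if and only if it is not amenable. This extends a theorem of Ab\'ert and Elek to its full range and answers questions of Tucker-Drob and of Burton and Kechris.

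We also find a free weakly mixing action of a Kazhdan group that is a factor of every ergodic action weakly containing it.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group. By an \emph{action} we mean a measure preserving action on a standard probability space. For actions $f$ on $(Y,\nu)$ and $g$ on $(X,\mu)$, one says that $f$ \emph{weakly contains} $g$, written $f\succeq g$, if for any measurable $A_1,\dots,A_n\subseteq X$, finite $F\subseteq\Gamma$ and $\varepsilon>0$ one can find measurable $B_1,\dots,B_n\subseteq Y$ with
\[
|\nu(\gamma B_i\cap B_j)-\mu(\gamma A_i\cap A_j)|<\varepsilon\qquad(i,j\le n,\ \gamma\in F).
\]
This notion is due to Kechris \cite{kechris}. Two actions are \emph{weakly equivalent} if each weakly contains the other, and \emph{weakly incomparable} if neither does. An action is \emph{strongly ergodic} if every asymptotically invariant sequence of sets is asymptotically null or conull.

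Every action weakly contains its factors. Ab\'ert and Elek \cite{AE} discovered a converse: a finite action that is weakly contained in a strongly ergodic action is a factor of it. They deduced that weakly equivalent strongly ergodic profinite actions are isomorphic. From this they obtained continuum many pairwise weakly incomparable free ergodic actions for finitely generated non-abelian free groups and for infinite linear groups with property (T). Ioana and Tucker-Drob \cite{IT} extended the first result from finite to measure distal actions, and Ibarluc\'ia and Tsankov \cite{IbT} did the same for the second.

A non-amenable group may have no non-trivial distal action, so these theorems do not reach all groups. Our main result gives rigidity within a family of mixing actions that exists for every non-amenable group.

\begin{theorem}\label{main}
Let $\Gamma$ be a countable non-amenable group. There are actions $f_1,f_2,\dots$ of $\Gamma$ by automorphisms of compact abelian groups whose products $f_I=\prod_{j\in I}f_j$ $(\emptyset\ne I\subseteq\N)$ have the following properties.

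1) Each $f_I$ is free, and its Koopman representation on the functions of mean zero is an infinite multiple of the regular representation. In particular, $f_I$ is mixing and strongly ergodic.

2) $f_I\succeq f_J$ if and only if $f_J$ is a factor of $f_I$, and this happens if and only if $J\subseteq I$.
\end{theorem}

So two of these actions are weakly equivalent only if they are isomorphic, although all of them have the spectrum of a Bernoulli shift. We obtain the exact range of the counting theorem of Ab\'ert and Elek.

\begin{theorem}\label{many}
A countable group has continuum many pairwise weakly incomparable free ergodic actions if and only if it is not amenable. In that case the actions can be chosen mixing, strongly ergodic, and pairwise incomparable for stable weak containment.
\end{theorem}

Here $f$ \emph{stably} weakly contains $g$ if $f\times\mathrm{id}\succeq g\times\mathrm{id}$, where $\mathrm{id}$ is the trivial action on $[0,1]$. Whether every non-amenable group has continuum many weak equivalence classes of free ergodic actions is recorded as open by Tucker-Drob \cite[Section 4]{TD}. Bowen and Tucker-Drob \cite{BT} obtained continuum many classes for groups containing a non-abelian free subgroup. For general groups, Burton and Kechris \cite[Section 3.4]{BK} ask whether there can even be a non-amenable group all of whose strongly ergodic actions are weakly equivalent to the Bernoulli shift. Theorem \ref{many} shows that there is none.

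The actions $f_j$ are expander codes in the sense of Tanner \cite{tanner} and Sipser and Spielman \cite{SS}, placed on Cayley graphs of $\Gamma$. The closest earlier result is that of Austin, Bowen and Shriver \cite{ABS}: certain parity check subshifts over free products of finite cyclic groups are not weakly contained in a Bernoulli shift. Their proof uses random sofic approximations. Other obstructions to weak containment in a Bernoulli shift were found by Fr\k{a}czyk \cite{fraczyk} for exact groups.

Our basic mechanism is to perturb an approximate factor map continuously, and then to show by expansion that its image cannot move continuously. For Bernoulli shifts this idea is familiar from the work of Popa \cite{popa}, Chifan and Ioana \cite{CI}, and Gamarnik and Sudan \cite{GS}. The new difficulty is that the action we must perturb is itself a product of rigid codes. We therefore use perturbations that are \emph{not} equivariant and control their dependence on a base point.

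\bigskip

Theorem \ref{main} compares actions inside one family. Our last result shows that rigidity against \emph{all} strongly ergodic actions also occurs outside the distal class, which was suggested in \cite{IT} to be the likely limit.

\begin{theorem}\label{wm}
There are a countable group with property (T) and a free weakly mixing action $g$ of it, such that $g$ is a factor of every ergodic action that weakly contains $g$.
\end{theorem}

We do not obtain a description of all actions with this property.

\begin{problem}
Does a non-abelian free group have a strongly ergodic, non-distal action that is a factor of every strongly ergodic action weakly containing it?
\end{problem}

Section \ref{prelim} fixes notation and supplies nearly Ramanujan Cayley graphs. The codes are introduced in Section \ref{codes}. Section \ref{criterion} gives a criterion for an action not to weakly contain a code, and Section \ref{weights} constructs the perturbations that it requires. Theorems \ref{main} and \ref{many} are proved in Section \ref{rigidity}. Section \ref{wmsec}, which is independent of Sections \ref{codes}--\ref{rigidity}, contains the proof of Theorem \ref{wm}.

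\section{Preliminaries}\label{prelim}

Groups act from the left, and $(\gamma\varphi)(x)=\varphi(\gamma^{-1}x)$. Compact groups are metrizable and carry their Haar probability measure.

\bigskip
\noindent\textbf{Weak containment.} We use the following standard reformulation (see \cite[Section 2.2]{BK}). We have $f\succeq g$ if and only if, for every finite valued measurable map $\varphi_0$ on the space of $g$ and every finite $F\subseteq\Gamma$, the joint law of $(\gamma\varphi_0)_{\gamma\in F}$ is a limit of joint laws of $(\gamma\varphi)_{\gamma\in F}$, with $\varphi$ defined on the space of $f$.

\bigskip
\noindent\textbf{Cayley graphs.} Let $s_1,\dots,s_n\in\Gamma\setminus\{1\}$. Repetitions are allowed and the $s_i$ need not generate $\Gamma$. Let $S$ be the list of the $D=2n$ formal symbols $s_i^{\pm1}$, which we also evaluate in $\Gamma$. The Cayley graph of $S$ has vertex set $\Gamma$ and, for each $u\in\Gamma$ and $i\le n$, one edge joining $u$ to $us_i$. We write $e(u,s)=e(us,s^{-1})$ for the edge that leaves $u$ with label $s\in S$. The graph is $D$-regular, it has no loops, and $\Gamma$ acts freely on its edge set $E$. Parallel edges are always counted separately.

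Let $\|S\|$ be the norm of $\sum_{s\in S}s$ in the regular representation; this is the norm of the adjacency operator. We put
\[
\lambda=D^{10/19},\quad\text{so that}\quad D=\lambda^{1.9},
\]
and call $S$ \emph{good} if $\|S\|<\lambda$ and $\lambda\ge10^{100}$.

\bigskip
\noindent\textbf{Actions of Lebesgue type.} An action is of \emph{Lebesgue type} if its Koopman representation on the functions of mean zero embeds in a multiple of the regular representation. This class contains the Bernoulli shifts and is closed under products. It contains every action by automorphisms of a compact abelian group in which the non-trivial characters have finite stabilizers. Actions of Lebesgue type are mixing. If $\Gamma$ is not amenable, they have spectral gap and hence are strongly ergodic.

For such an action, a good $S$ and a set $B$ of measure $\beta\le1/12$, the number of $s\in S$ with $s^{-1}x\in B$ has mean $D\beta$ and variance at most $\lambda^2\beta$. By Chebyshev's inequality,
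\begin{equation}\label{cheb}
\PP\big(|\{s\in S: s^{-1}x\in B\}|\ge D/6\big)\le144(\lambda/D)^2\beta .
\end{equation}

\bigskip
\noindent\textbf{Spectral measures.} Let $\chi$ be a finite valued measurable map on a compact abelian group $Y$. For a character $m$ put $\sigma_\chi(m)=\sum_c|\widehat{1_{\{\chi=c\}}}(m)|^2$. This is a probability measure on the dual of $Y$. If $H\le Y$ is closed and $y\in Y$, $h\in H$ are independent and uniform, then Parseval's identity gives
\begin{equation}\label{parseval}
\PP\big(\chi(y)\ne\chi(y+h)\big)=\sigma_\chi(\{m: m|_H\ne1\}).
\end{equation}

\bigskip
\noindent\textbf{Nearly Ramanujan Cayley graphs.} The next lemma is a form of the operator amplification theorem of Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}, which builds on \cite{BaT,tashma}. As we need no algorithm, a short version of the argument suffices.

\begin{lemma}\label{ramanujan}
A countable non-amenable group has good lists $S$ of arbitrarily large size.
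\end{lemma}

\noindent\textbf{Proof.} We identify group elements with unitaries on $\ell^2(\Gamma)$. By Kesten's theorem, the average of some finite symmetric set $S_0$ has norm $\rho<1$. For $r\ge1$ let $n=|S_0|^r$ and let $t_i$ $(i\in\Z/n)$ list the $r$-fold products from $S_0$. Their average $T$ has norm at most $\mu=\rho^r$.

Let $b=40$ and $\Omega=(\Z/n)^b$. By Hoeffding's inequality and a union bound, there is a list of $d=\lceil c\mu^{-2}\log|\Omega|\rceil$ elements of $\Omega$ on which every non-trivial character has average of modulus at most $\mu$; here $c$ is an absolute constant. On $\ell^2(\Omega;\ell^2(\Gamma))$, let $A$ be the average of the translations by these elements and let $P$ be the projection onto the constant functions. Then $\|A-P\|\le\mu$. Let $M_i$ multiply the value at $\omega$ by $t_{\omega_i}$. For $1\le i<j\le b$ we have
\[
PM_iAM_{i+1}\cdots AM_{j-1}P=T^{j-i}P .
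\]
Indeed, once the translations are fixed, the factors read distinct shifted coordinates of a uniform element of $\Omega$, and these are independent and uniform.

In $B=AM_1AM_2\cdots AM_b$ substitute $A=P+(A-P)$, and group the terms by the first place $i$ and the last place $j\ge i$ at which $P$ is chosen. Each group has norm at most $\mu^{i-1}\mu^{j-i}\mu^{b-j}$, and the term without $P$ has norm at most $\mu^b$. Thus $\|B\|\le b^2\mu^{b-1}$. Since $\log d=2\log(1/\mu)+O(\log r)$ and $(b-1)/2b>0.48$, we can fix $r$ with $\|B\|<d^{-0.48b}$.

On the constant functions, $PB^kP$ is the average of a list of $N=|\Omega|d^{bk}$ group elements. For large $k$ the sum of this list has norm at most $N^{0.52}$, so at most $N^{0.52}$ of its entries equal $1$. Deleting them does not increase the norm, as all matrix entries are non-negative. Adding inverses gives a list $S$ with $D\ge N$ and $\|S\|\le2N^{0.52}<D^{10/19}$ for large $k$. $\square$

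\section{Expander codes as actions}\label{codes}

Let $S$ be good and let $q\ge D$ be a prime. Embed the list $S$ injectively in $\F_q$, and let $C\le\F_q^S$ consist of the restrictions of the polynomials of degree less than $D/2$. We need two properties of this Reed--Solomon code.

\medskip
(C1) Any values on at most $D/2$ coordinates extend to an element of $C$.

(C2) Distinct elements of $C$ differ in more than $D/2$ coordinates.
\medskip

For $x\in\F_q^E$ and a vertex $u$, let $x|_u=(x(e(u,s)))_{s\in S}$. The \emph{code} of $S$ is the compact group
\[
X_S=\{x\in\F_q^E : x|_u\in C\text{ for all }u\in\Gamma\}.
\]
Its elements are called \emph{codewords}. The group $\Gamma$ acts on $X_S$ by $(\gamma x)(e)=x(\gamma^{-1}e)$.

\begin{lemma}\label{basic}
The coordinates of a random codeword are uniform in $\F_q$, and the action on $X_S$ is free. Every non-trivial character of $X_S$ has finite stabilizer, and there are infinitely many free orbits of characters.
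\end{lemma}

\noindent\textbf{Proof.} A \emph{check at $u$} is a vector $c_u\in\F_q^E$ that is supported on the edges at $u$ and has $c_u|_u\in C^\perp$. By duality, each character has the form $x\mapsto\exp(2\pi i\langle c,x\rangle/q)$ with $c$ finitely supported, and it is trivial exactly when $c$ is a finite sum of checks. By (C1), a non-zero check has more than $D/2$ non-zero entries. For finite $U\subseteq\Gamma$, at most $\lambda|U|$ pairs $(u,s)$ have $u,us\in U$. So if all the $c_u$ are non-zero, then
\begin{equation}\label{checks}
\Big|\supp\sum_{u\in U}c_u\Big|\ge(D/2-\lambda)|U|\ge5|U| .
\end{equation}
In particular, distinct vectors with at most two non-zero entries give distinct characters.

It follows that the coordinates are uniform. For $\gamma\ne1$, the vectors $\delta_e-\delta_{\gamma e}$ give infinitely many characters that are trivial on the fixed subgroup of $\gamma$, so this subgroup is null. The vectors $\delta_e+\delta_{e'}$, with $e$ and $e'$ in different orbits of edges, give infinitely many free orbits.

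Suppose that the character of $c$ has infinite stabilizer. Choose $\gamma$ in the stabilizer so that $\supp c$ and $\supp\gamma c$ are at graph distance greater than $|\supp c|$. Write $c-\gamma c=\sum_{u\in U}c_u$ with non-zero checks. By (\ref{checks}), $|U|\le|\supp c|$, so no component of the graph induced on $U$ touches both supports. The sum of the $c_u$ over the components touching $\supp c$ is then equal to $c$. Hence the character is trivial. $\square$

\section{A criterion for non-containment}\label{criterion}

In this section $Y$ is a compact abelian group on which $\Gamma$ acts by automorphisms, with finite stabilizers of non-trivial characters. Let $(Z,\nu)$ be the product of $\Gamma$, with counting measure, and a standard $\sigma$-finite measure space. The group $\Gamma$ acts on the first coordinate of $Z$.

A \emph{noise} is a family $(H_z)_{z\in Z}$ of closed subgroups of $Y$ such that the set
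\[
K(m)=\{z\in Z: m|_{H_z}\ne1\}
\]
is measurable for each character $m$. No equivariance is assumed. The \emph{translate} of the noise by $a\in\Gamma$ is the noise $H^a_z=aH_{a^{-1}z}$, and we denote its sets by $K^a(m)$. For a second noise $\tilde H$ we write $\tilde K(m)$ and $\tilde K^a(m)$.

\begin{proposition}\label{crit}
Let $S$ be good, and let $L\ge1$ satisfy $L(\lambda/D)^2\le10^{-4}$. Suppose that there are noises $H$ and $\tilde H$ such that, for every non-trivial character $m$ of $Y$,

(a) $0<\nu(K(m))<\infty$;

(b) $\nu(\tilde K(m))\le L\,\nu(K(m))$;

(c) $\nu(K^s(m)\setminus\tilde K(m))\le\frac1{100}\nu(K^s(m))$ for all $s\in S$.

\noindent Then the action on $Y$ does not weakly contain the action on $X_S$.
\end{proposition}

\noindent\textbf{Proof.} Put $\eta=1/100$. Translating (c) by $s^{-1}$ and using the symmetry of $S$, we get
\begin{equation}\label{cprime}
\nu(K(m)\setminus\tilde K^s(m))\le\eta\,\nu(K(m))\qquad(s\in S).
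\end{equation}
Suppose that weak containment holds. Let $\theta=1/(48L)$ and $\varepsilon=\theta/10$. We simulate the map $x\mapsto x|_1$ by a measurable map $\varphi:Y\to C$. Write $\varphi_s(y)=\varphi(s^{-1}y)$, and let $\chi_s(y)=\varphi_s(y)(s^{-1})\in\F_q$ be the value that the neighbor $s$ assigns to the edge $e(1,s)$. Call $y$ \emph{consistent} if $\varphi(y)(s)=\chi_s(y)$ for all $s\in S$. We can choose $\varphi$ so that $y$ is consistent with probability at least $1-\varepsilon$ and, by Lemma \ref{basic}, so that no value of $\varphi$ has probability above $2/3$.

\medskip
\noindent\emph{Step 1: the perturbation.} Let $\Pi$ be a Poisson process on $Z$ of intensity $t\nu$. Let $H(\Pi)$ be the closed subgroup generated by the $H_z$ with $z\in\Pi$, and define $\tilde H(\Pi)$ and $\tilde H^s(\Pi)$ in the same way. A character $m$ is trivial on $H(\Pi)$ exactly when $\Pi$ misses $K(m)$. Given $\Pi$, take independent uniform $y\in Y$ and $h\in H(\Pi)$, and put $y'=y+h$. Then $(y,\Pi)$ and $(y',\Pi)$ have the same law. By (\ref{parseval}), every finite valued $\chi$ satisfies
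\begin{equation}\label{sens}
\PP(\chi(y)\ne\chi(y'))=\sum_m\sigma_\chi(m)\big(1-e^{-t\nu(K(m))}\big).
\end{equation}
For $\chi=\varphi$, condition (a) shows that this is continuous in $t$, vanishes at $t=0$, and tends to $1-\sum_c\PP(\varphi=c)^2\ge1/3$ as $t\to\infty$. Fix $t$ so that
\[
\PP(\varphi(y)\ne\varphi(y'))=\theta .
\]
Then $\PP(\chi_s(y)\ne\chi_s(y'))\le\theta+2\varepsilon$ for every $s\in S$.

\medskip
\noindent\emph{Step 2: unstable neighbors.} Let $p(y,\Pi)$ be the probability that $\varphi(y+\tilde h)\ne\varphi(y)$ for a uniform $\tilde h\in\tilde H(\Pi)$. By (\ref{parseval}), (b) and the inequality $1-e^{-Lx}\le L(1-e^{-x})$, we have $\EE p\le L\theta$. So the set $B=\{p>1/4\}$ has measure at most $4L\theta=1/12$.

Call $s\in S$ \emph{unstable} for $(y,\Pi)$ if $(s^{-1}y,s^{-1}\Pi)\in B$. Since $\tilde H^s(\Pi)=s\tilde H(s^{-1}\Pi)$, this says that adding a uniform element of $\tilde H^s(\Pi)$ to $y$ changes $\varphi_s$ with probability above $1/4$. The action on the pairs $(y,\Pi)$ is the product of $Y$ and a Bernoulli shift, so it is of Lebesgue type. By (\ref{cheb}),
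\begin{equation}\label{unstable}
\PP(\text{at least $D/6$ labels are unstable})\le576L(\lambda/D)^2\theta\le0.06\,\theta .
\end{equation}

\medskip
\noindent\emph{Step 3: moved neighbors.} Let $F_s(y)\in\ell^2(\F_q)$ be the law of $\chi_s(y+\tilde h)$ for a uniform $\tilde h\in\tilde H^s(\Pi)$. In the Fourier expansion, this averaging keeps exactly the characters that are trivial on $\tilde H^s(\Pi)$. Hence
\[
\EE\|F_s(y)-F_s(y')\|^2=2\sum_m\sigma_{\chi_s}(m)\,\PP\big(\Pi\cap\tilde K^s(m)=\emptyset,\ \Pi\cap K(m)\ne\emptyset\big).
\]
The event on the right forces $\Pi$ to miss $K(m)\cap\tilde K^s(m)$ and to meet $K(m)\setminus\tilde K^s(m)$. With $x=t\nu(K(m))$, inequality (\ref{cprime}) bounds its probability by
\[
e^{-(1-\eta)x}\eta x\le\frac{\eta}{1-\eta}\big(1-e^{-(1-\eta)x}\big)\le2\eta(1-e^{-x}).
\]
By (\ref{sens}), the expectation above is therefore at most $4\eta(\theta+2\varepsilon)$. Call $s$ \emph{moved} if $\|F_s(y)-F_s(y')\|^2\ge1/2$. Two applications of Markov's inequality give
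\begin{equation}\label{moved}
\PP(\text{at least $D/6$ labels are moved})\le48\eta(\theta+2\varepsilon).
\end{equation}

\medskip
\noindent\emph{Step 4: the contradiction.} Suppose that $y$ and $y'$ are consistent and $\varphi(y)\ne\varphi(y')$. By (C2), more than $D/2$ labels $s$ have $\chi_s(y)\ne\chi_s(y')$. If such an $s$ is unstable neither for $(y,\Pi)$ nor for $(y',\Pi)$, then $F_s(y)$ and $F_s(y')$ put mass at least $3/4$ on two different points, so $s$ is moved. Thus one of these three classes contains at least $D/6$ labels. By (\ref{unstable}) and (\ref{moved}),
\[
\theta\le2\varepsilon+0.12\,\theta+0.48(\theta+2\varepsilon)<0.9\,\theta ,
\]
which is absurd. $\square$

\section{Weights and noise on a code}\label{weights}

Throughout this section $S$ is good, $X=X_S$ and $\Lambda=\lambda^{6/5}$.

Here is the plan. A codeword cannot be changed at one edge alone: the change has to be propagated to infinity. We choose the direction of propagation by means of a weight function on the vertices, and this gives a noise on $X$. Translating the noise changes the weight. Lemma \ref{residual} shows that most of the effect of a perturbation does not depend on the direction of propagation. Lemma \ref{cost} compares the rates at which perturbations start for nearby weights.

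\bigskip
\noindent\textbf{Weights.} A \emph{weight} is a function $\psi:\Gamma\to(0,\infty)$ that tends to infinity and satisfies, for all $u\in\Gamma$ and $r>0$,
\begin{equation}\label{weight}
|\{s\in S:\psi(us)\le r\psi(u)\}|\le\lambda r^{2/3}.
\end{equation}
If $\psi$ is a weight, then so is $\psi^a(u)=\psi(a^{-1}u)$.

\begin{lemma}\label{green}
Let $S'$ be another good list, with parameter $\lambda'$. There is a weight $\psi$ for $S$ such that $\psi(au)\le(\lambda')^{3/2}\psi(u)$ for all $a\in S'$ and $u\in\Gamma$.
\end{lemma}

\noindent\textbf{Proof.} The operators $AG(u)=\sum_{s\in S}G(us)$ and $A'G(u)=\sum_{a\in S'}G(au)$ on $\ell^2(\Gamma)$ commute, preserve positivity, and have norms less than $\lambda$ and $\lambda'$. Take a strictly positive $G_0\in\ell^2(\Gamma)$ and put
\[
G=\sum_{i,k\ge0}(A/\lambda)^i(A'/\lambda')^kG_0 .
\]
Then $G$ is strictly positive and lies in $\ell^2(\Gamma)$. It satisfies $AG\le\lambda G$ and $A'G\le\lambda'G$. The first inequality gives (\ref{weight}) for $\psi=G^{-3/2}$. The second gives $G(a^{\pm1}u)\le\lambda'G(u)$ for $a\in S'$, and hence the stated bound. $\square$

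\bigskip
Fix a weight $\psi$. An edge $uv$ is \emph{steep from $u$} if $\psi(v)\ge\Lambda\psi(u)$. By (\ref{weight}), all but at most $\lambda^{9/5}\le D/4$ of the edges at $u$ are steep from $u$. The \emph{descendants} of $u$ are the vertices, including $u$, that can be reached from $u$ by following steep edges upwards. Let $T(u)$ be the set of edges that are steep from a descendant of $u$. For $J\subseteq E$, let $T(J)$ be the union of $J$ and the sets $T(u)$, where $u$ runs over the endpoints of the edges in $J$. Let $X(u)$ and $X(J)$ be the groups of codewords supported on $T(u)$ and $T(J)$.

Since $\psi$ tends to infinity, every set of vertices can be listed in non-decreasing order of weight. For the same reason, each edge lies in only finitely many of the sets $T(u)$ and $T(\{e\})$. When a second weight $\psi'$ is present, its objects carry a prime. We allow $\psi'=\psi$.

\begin{lemma}\label{correct}
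Let $b\in\F_q^E$, and let $U$ contain every vertex $u$ with $b|_u\notin C$. Then $b$ can be turned into a codeword by changing only edges that lie both in $\bigcup_{u\in U}T(u)$ and in $\bigcup_{u\in U}T'(u)$.
\end{lemma}

\noindent\textbf{Proof.} Call an edge doubly steep from $u$ if it is steep from $u$ for both weights. At most $D/2$ edges at $u$ are not of this kind. List the vertices reachable from $U$ along doubly steep edges in non-decreasing order of $\psi$. When the turn of $u$ comes, use (C1) to make the restriction to $u$ lie in $C$, changing only edges that are doubly steep from $u$. Apart from $u$, this affects only later vertices of the list. Each edge is changed at most once, so the process converges to a codeword. $\square$

\begin{lemma}\label{generate}
1) A codeword supported on $\bigcup_{u\in U}T(u)$ lies in the closed subgroup generated by the $X(u)$, $u\in U$.

2) For every $J\subseteq E$, the group $X(J)$ is the closed subgroup generated by the $X(\{e\})$, $e\in J$.
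\end{lemma}

\noindent\textbf{Proof.} 1) List the descendants of the vertices of $U$ as $v_1,v_2,\dots$ in non-decreasing order of weight. Suppose that the codeword $x_i$ is supported on edges steep from $v_i,v_{i+1},\dots$. Those of these edges that touch $v_i$ are steep from $v_i$. Restrict $x_i$ to them, extend by zero, and apply Lemma \ref{correct} at their upper endpoints. The correction does not touch $v_i$, so we get $h_i\in X(v_i)$ with $h_i|_{v_i}=x_i|_{v_i}$. Then $x_{i+1}=x_i-h_i$ is supported on edges steep from $v_{i+1},v_{i+2},\dots$. Thus $x_1=\sum_ih_i$, and each $X(v_i)$ lies in some $X(u)$ with $u\in U$.

2) For each $e\in J$ that is steep from neither endpoint, Lemma \ref{correct} turns $\delta_e$ into some $h_e\in X(\{e\})$ by changing only steep edges. For $x\in X(J)$, the sum $\sum x(e)h_e$ over these edges converges. Its difference from $x$ is supported on the union of the $T(u)$ over the endpoints $u$ of $J$. Now use 1) and the fact that $X(u)\le X(\{e\})$ when $u$ is an endpoint of $e$. $\square$

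\begin{lemma}\label{change}
Let $J$ be a set of edges at $u$ that contains all edges $\psi'$-steep from $u$. Let $U$ be the set of their other endpoints, and suppose that $\psi'(v)\ge\psi'(u)$ for all $v\in U$. Then
\[
X'(J)\le X(J)+\sum_{v\in U}X'(v).
\]
\end{lemma}

\noindent\textbf{Proof.} We have $T'(J)=J\cup\bigcup_{v\in U}T'(v)$, and no edge of $T'(v)$ with $v\in U$ touches $u$. Let $x\in X'(J)$, and let $b$ agree with $x$ on $J$ and vanish elsewhere. Then $b|_u=x|_u\in C$, so Lemma \ref{correct} applies to $b$ and $U$. It gives $h\in X(J)$ such that $x-h$ is supported on $\bigcup_{v\in U}T'(v)$. Apply Lemma \ref{generate} to $x-h$. $\square$

\bigskip
\noindent\textbf{The noise of a weight.} Let $Z=\Gamma\times(0,\infty)\times[0,1]^S$, and let $\nu$ be the product of counting measure and Lebesgue measure. A point $z=(u,\tau,\xi)$, which we call a \emph{seed at $u$}, selects the set of edges
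\[
J_\psi(z)=\Big\{e(u,s):\ \tau\le\psi(u)\le\psi(us),\ \ \xi_s\le\frac{\psi(us)}{\Lambda\psi(u)}\Big\}.
\]
This set is empty if $\tau>\psi(u)$. Otherwise it contains all the edges steep from $u$. The \emph{noise of $\psi$} is $H_z=X(J_\psi(z))$. Its translate by $a$ is the noise of $\psi^a$.

For a character $m$ of $X$, let $W(m)$ be the set of edges $e$ such that $m$ is non-trivial on $X(\{e\})$. It is finite, because $m$ depends on finitely many coordinates. By Lemma \ref{generate},
\begin{equation}\label{hit}
m|_{X(J)}\ne1\quad\Longleftrightarrow\quad J\cap W(m)\ne\emptyset .
\end{equation}
Taking $J=E$, we see that $W(m)\neq\emptyset$ when $m\ne1$. Put
\[
w_m(u)=\min\Big\{\psi(u),\ \sum\psi(v)/\Lambda\Big\},
\]
where the sum is over the edges $uv\in W(m)$ with $\psi(v)\ge\psi(u)$. For $p_i\in[0,1]$, the number $1-\prod(1-p_i)$ lies between $\frac12\min\{1,\sum p_i\}$ and $\min\{1,\sum p_i\}$. Together with (\ref{hit}), this gives
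\begin{equation}\label{size}
\frac12\sum_uw_m(u)\le\nu(K(m))\le\sum_uw_m(u).
\end{equation}
In particular, $0<\nu(K(m))<\infty$ for $m\ne1$.

\begin{lemma}\label{residual}
Let $\psi,\psi'$ be any two weights and let $m$ be a character. The seeds $z\in K'(m)$ for which $m$ is trivial on $X(J_{\psi'}(z))$ form a set of measure at most $\lambda^{-1/5}\nu(K'(m))$.
\end{lemma}

\noindent\textbf{Proof.} Let $V$ be the set of vertices $v$ such that $m$ is non-trivial on $X'(v)$. Every seed $(v,\tau,\xi)$ with $v\in V$ and $\tau\le\psi'(v)$ lies in $K'(m)$, so $\sum_{v\in V}\psi'(v)\le\nu(K'(m))$.

Let $z$ be a seed at $u$ as in the statement. By Lemma \ref{change}, $J_{\psi'}(z)$ contains an edge $uv$ with $v\in V$. For a fixed $v$, condition (\ref{weight}) allows at most $\lambda$ edges $uv$ with $\psi'(u)\le\psi'(v)$. Each of them is selected by a set of seeds at $u$ of measure at most $\psi'(v)/\Lambda$. So the seeds in question have measure at most $(\lambda/\Lambda)\sum_{v\in V}\psi'(v)$. $\square$

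\begin{lemma}\label{cost}
Let $S'$ and $\psi$ be as in Lemma \ref{green}. Define
\[
\tilde J(z)=\bigcup_{a\in S'}J_{\psi^a}(z),\qquad\tilde H_z=X(\tilde J(z)).
\]
Let $\kappa=(\lambda')^{3/2}$ and $n=\min\{D,\lambda(\lambda')^2\}$. Then every character $m$ satisfies
\[
\nu(\tilde K(m))\le2\kappa(1+2\log\kappa)(2+n/\Lambda)\,\nu(K(m)).
\]
\end{lemma}

\noindent\textbf{Proof.} Write $\kappa_1=\kappa(1+2\log\kappa)$. Each $\psi^a$ with $a\in S'$ lies between $\psi/\kappa$ and $\kappa\psi$. Consider an edge $e=e(u,s)$, and put $v=us$ and $r=\psi(v)/\Lambda$. If $z=(u,\tau,\xi)$ and $e\in\tilde J(z)$, then
\[
\tau\le\kappa\psi(u),\qquad\tau\xi_s\le\kappa r,\qquad\xi_s\le\kappa^2r/\psi(u),\qquad\psi(u)\le\kappa^2\psi(v).
\]
Hence the seeds at $u$ with $e\in\tilde J(z)$ have measure at most
\[
\int_0^{\psi(u)/\kappa}\frac{\kappa^2r}{\psi(u)}\,d\tau+\int_{\psi(u)/\kappa}^{\kappa\psi(u)}\frac{\kappa r}{\tau}\,d\tau=\kappa_1r .
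\]
By (\ref{hit}), a seed $z$ at $u$ lies in $\tilde K(m)$ exactly when $\tilde J(z)$ contains an edge $uv\in W(m)$. We distinguish two cases.

\medskip
\noindent Case 1: $\psi(v)\ge\psi(u)$. For a fixed $u$, such seeds have measure at most $\kappa\psi(u)$, and also at most $\kappa_1\sum\psi(v)/\Lambda$, the sum being the one in the definition of $w_m(u)$. So they contribute at most $\kappa_1w_m(u)$.

\medskip
\noindent Case 2: $\psi(v)<\psi(u)\le\kappa^2\psi(v)$. Now we group the edges by $v$. By (\ref{weight}), there are at most $n$ such edges at $v$, and each contributes at most $\kappa_1\psi(v)/\Lambda$. Their total is at most $\kappa_1(n/\Lambda)\psi(v)$. Since $\psi(v)<\psi(u)$, it is also at most $\kappa_1$ times the sum in the definition of $w_m(v)$. So it is at most $\kappa_1(1+n/\Lambda)w_m(v)$.

\medskip
Summing over all vertices and using (\ref{size}) proves the lemma. $\square$

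\section{Weak containment rigidity of products of codes}\label{rigidity}

\noindent\textbf{Proof of Theorem \ref{main}.} By Lemma \ref{ramanujan}, there are good lists $S_1,S_2,\dots$ whose parameters satisfy $\lambda_{j+1}\ge\lambda_j^{20}$. Let $f_j$ be the action on $X_j=X_{S_j}$.

By Lemma \ref{basic}, each $f_I$ is free, its non-trivial characters have finite stabilizers, and it has infinitely many free orbits of characters. So its Koopman representation on the functions of mean zero both contains and is contained in the infinite multiple of the regular representation. It is therefore isomorphic to it. This proves 1).

If $J\subseteq I$, then $f_J$ is a factor of $f_I$, and so $f_I\succeq f_J$. Since weak containment is transitive, 2) will follow once we show, for each $j$, that $Y=\prod_{l\ne j}X_l$ does not weakly contain $X_j$.

For every $l\ne j$, apply Lemma \ref{green} with $S=S_l$ and $S'=S_j$ to get a weight $\psi_l$. On the seed space $Z_l$ of $X_l$, take the noise $H$ of $\psi_l$ and the noise $\tilde H$ of Lemma \ref{cost}. Viewing $X_l$ as a subgroup of $Y$, we obtain two noises on $Y$ indexed by the disjoint union $Z$ of the $Z_l$. A character $m$ of $Y$ has finitely many non-trivial components $m_l$, and $K(m)$ is the disjoint union of the sets $K(m_l)\subseteq Z_l$. The same holds for $K^s$ and $\tilde K$. So it suffices to check the conditions of Proposition \ref{crit}, for the list $S_j$, on each $X_l$ separately.

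Condition (a) is (\ref{size}). Let $s\in S_j$ and $\psi'=\psi_l^s$. Then $X_l(J_{\psi'}(z))\le\tilde H_z$, so (c) follows from Lemma \ref{residual} and $\lambda_l^{-1/5}\le1/100$.

For (b) we bound the number $n/\Lambda$ of Lemma \ref{cost}. We have
\[
n/\Lambda\le\lambda_j^2\lambda_l^{-1/5}\le1\quad\text{if }l>j,\qquad
n/\Lambda\le D_l\le\lambda_j^{1/10}\quad\text{if }l<j .
\]
In both cases the constant of Lemma \ref{cost} is at most
\[
6\lambda_j^{1.6}(1+3\log\lambda_j)\le\lambda_j^{1.7}=:L .
\]
Finally, $L(\lambda_j/D_j)^2=\lambda_j^{-1/10}\le10^{-4}$. So Proposition \ref{crit} applies, and the theorem is proved. $\square$

\bigskip
\noindent\textbf{Remark.} For $l=j$, conditions (a) and (c) still hold. However, $n/\Lambda=\lambda_j^{0.7}$, which makes the constant in (b) too large. This is the only place where the separation of the $\lambda_j$ is used.

\bigskip
\noindent\textbf{Proof of Theorem \ref{many}.} All free ergodic actions of an amenable group are weakly equivalent \cite{kechris}. Let $\Gamma$ be non-amenable. For $A\subseteq\N$ put $I(A)=\{2n:n\in A\}\cup\{2n+1:n\notin A\}$. None of these sets contains another, so the actions $f_{I(A)}$ are pairwise weakly incomparable. An ergodic action that is weakly contained in an action is weakly contained in almost every ergodic component of it \cite[Theorem 3.12]{TD}. Hence, for ergodic $f$ and $g$, the relation $f\times\mathrm{id}\succeq g\times\mathrm{id}$ implies $f\succeq g$. This gives the last assertion. $\square$

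\section{A weakly mixing action that is rigid}\label{wmsec}

In this section we prove Theorem \ref{wm}. Property (T) of a stabilizer will turn an approximate factor map into an equivariant family of functions. The linearity test of Blum, Luby and Rubinfeld \cite{BLR}, in the Fourier form of \cite{BCHKS}, will then correct this family to a true factor map.

Let $V_0$ be the $\F_2$-vector space with basis $(e_i)_{i\in\Z}$. Let $R$ be the unital ring generated by the shifts $t^{\pm1}$ and the coordinate projection $p$ onto $e_0$. Let $\Delta=EL_3(R)$, acting on $V_0^3$. It is generated by the elementary matrices whose off-diagonal entry is $1$, $t^{\pm1}$ or $p$. Ershov and Jaikin-Zapirain \cite{EJ} proved that $EL_3(R)$ has property (T) for every finitely generated unital ring $R$.

Put $V=\F_2v\oplus V_0^3$, and let $\Delta$ fix $v$. Let $N$ be the group of automorphisms of $V$ whose matrices differ from the identity in finitely many entries. It is transitive on the linearly independent $k$-tuples, for every $k$. The elements of $\Delta$ are band matrices, so they normalize $N$. We set $\Gamma=N\Delta$ and let $H$ be the stabilizer of $v$ in $\Gamma$.

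\begin{lemma}\label{kazhdan}
The groups $H$ and $\Gamma$ have property (T).
\end{lemma}

\noindent\textbf{Proof.} The ring $R$ contains the matrix units $t^ipt^{-j}$. So $\Delta$ contains the elementary transvections between different copies of $V_0$ and, by taking commutators, all elementary transvections of $V_0^3$. Hence every element of $H$ is the product of an element of $\Delta$ and a map that fixes $v$ and sends $x\in V_0^3$ to $x+\alpha(x)v$, where $\alpha$ is a finitely supported functional. The maps with $\alpha\ne0$ are conjugate under $\Delta$. Thus $H$ consists of two double cosets of $\Delta$. As $\Gamma$ is $2$-transitive on $V\setminus\{0\}$, it consists of two double cosets of $H$.

A group consisting of finitely many double cosets of a Kazhdan subgroup is Kazhdan. Indeed, an almost invariant unit vector is close to a vector fixed by the subgroup. That vector is moved uniformly little by the whole group, so it is close to an invariant vector. $\square$

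\bigskip
Let $A=\mathrm{Hom}(V,\{\pm1\})$ and let $g$ be the diagonal action of $\Gamma$ on $A^{\N}$. Every non-trivial character of $A^\N$ has an infinite orbit, so $g$ is weakly mixing. Every $\gamma\ne1$ fixes a subgroup of $A$ of measure at most $1/2$, so $g$ is free.

\begin{lemma}\label{decode}
Let $\Gamma$ act ergodically on $Y$, and let $u:Y\to\{\pm1\}$ be measurable and $H$-invariant. Put $u_{\gamma v}=\gamma u$ and $u_0=1$. Suppose that $\PP(u_au_b\ne u_{a+b})=\delta<10^{-3}$ for one, and hence every, independent pair $a,b\in V$. Then there is an equivariant measurable map $\chi:Y\to A$ with $\PP(\chi(y)(v)\ne u(y))\le\delta$.
\end{lemma}

\noindent\textbf{Proof.} Let $V_n$ be spanned by $v$ and the three copies of the $e_i$ with $|i|\le n$. Then $|V_{n+1}:V_n|=64$, and $N$ is the increasing union of the finite groups $GL(V_n)$.

The proportion of independent pairs in $V_n$ with $u_a(y)u_b(y)\ne u_{a+b}(y)$ is the $GL(V_n)$-average of the indicator of this event for one fixed pair. By the reverse martingale theorem, it converges almost everywhere to the conditional expectation of that indicator on the $N$-invariant sets. This limit does not depend on the pair, and $N$ is normal in $\Gamma$. So the limit is $\Gamma$-invariant and equals $\delta$.

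Consequently, for almost every $y$, the Fourier coefficients $\hat u$ of the function $a\mapsto u_a(y)$ on $V_n$ satisfy
\[
1-2\delta+o(1)=\sum\hat u^3\le\max\hat u .
\]
So some character $\chi_n(y)$ of $V_n$, which we choose measurably, differs from this function on a proportion at most $\delta+o(1)$ of $V_n$.

Let $\gamma$ be an element of $N$ or one of the listed generators of $\Delta$. For large $n$ we have $\gamma^{-1}V_n\subseteq V_{n+1}$. Since $u_a(\gamma y)=u_{\gamma^{-1}a}(y)$, the characters $\chi_{n+1}(y)\circ\gamma^{-1}$ and $\chi_n(\gamma y)$ differ on a proportion at most $65\delta+o(1)$ of $V_n$. Distinct characters differ on half of $V_n$, so these two are eventually equal. For $\gamma=1$, this shows that the $\chi_n(y)$ eventually extend one another and define some $\chi(y)\in A$. For the other $\gamma$, it shows that $\chi$ is equivariant.

Finally, $\PP(\chi(y)(a)\ne u_a(y))$ is the same for all $a\ne0$. Averaging over $V_n$ and letting $n\to\infty$ bounds it by $\delta$. $\square$

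\bigskip
\noindent\textbf{Proof of Theorem \ref{wm}.} Let an ergodic action of $\Gamma$ on $Y$ weakly contain $g$. The equivariant measurable maps $Y\to A$, taken modulo null sets, form an $\F_2$-vector space $\mathcal E$ under pointwise multiplication.

We first claim that linearly independent $\chi^1,\dots,\chi^k\in\mathcal E$ have Haar measure on $A^k$ as their joint law. Let $k=1$. The Fourier transform of the law is constant on $V\setminus\{0\}$, so the law is a mixture of Haar measure and the point mass at the identity. By ergodicity it is Haar measure.

For general $k$, a non-trivial character of $A^k$ pulls back to a function $\prod_{r=1}^s\zeta^r(y)(b_r)$, where $s\ge1$, the $b_r\in V$ are linearly independent, and the $\zeta^r$ are non-empty products of the $\chi^i$. By $N$-invariance, its integral does not change if $b_1$ is replaced by any $b$ outside the span of $b_2,\dots,b_s$. By the case $k=1$, the functions $y\mapsto\zeta^1(y)(b)$ are orthonormal. Bessel's inequality now forces the integral to vanish, and the claim follows.

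It remains to show that $\mathcal E$ is infinite dimensional, for then an infinite linearly independent sequence in $\mathcal E$ is a factor map onto $A^\N$. Fix $k$. Evaluating the first $k$ coordinates of $A^\N$ at $v$ gives $k$ independent uniform signs. They are $H$-invariant and satisfy the identity of Lemma \ref{decode} exactly. We simulate them on $Y$ by signs that are almost invariant under a Kazhdan set of $H$, and replace each by the sign of its projection onto the $H$-invariant functions. By Lemma \ref{kazhdan}, this changes them as little as we wish.

We obtain $H$-invariant functions $u^1,\dots,u^k$ that satisfy Lemma \ref{decode} with errors less than $\min\{10^{-3},1/4k\}$, and such that each non-empty product of them equals $-1$ with probability above $1/3$. Let $\chi^1,\dots,\chi^k\in\mathcal E$ be the maps given by that lemma. Each non-empty product of the $\chi^i$ takes the value $-1$ at $v$ with probability above $1/3-1/4>0$. So the $\chi^i$ are linearly independent, and $\dim\mathcal E\ge k$. $\square$

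\end{document}
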